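\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ag}{\mathfrak{a}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\U}{{\rm U}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\ot}{\otimes}
\newcommand{\di}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cri}{{\rm cri}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\qdet}{qdet}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
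\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf Center of the quantum affine vertex algebra\\[0.2em]
for an arbitrary simple Lie algebra and $r$-matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the center of the Etingof--Kazhdan quantum affine vertex algebra
for every simple Lie algebra and every quantization of a classical $r$-matrix with
spectral parameter. At exactly one level it is a commutative flat deformation of the
whole Feigin--Frenkel center, with algebraically independent topological generators
obtained from transfer matrices. At all other levels it is trivial.
\end{abstract}

\section{Introduction}

P.~Etingof and D.~Kazhdan~\cite{ek5} introduced {\em quantum vertex algebras} and attached
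one to each of the rational, trigonometric and elliptic $R$-matrices of type $A$.
These {\em quantum affine vertex algebras} deform the affine vertex algebra $V^k(\g)$, whose
center $\z(\widehat\g)$ at the critical level was described by B.~Feigin and
E.~Frenkel~\cite{ff}; see also~\cite{f}. The {\em center} of a quantum vertex algebra was defined
in~\cite{jkmy} and computed there for the rational $R$-matrix of type $A$.
The trigonometric $R$-matrix of type $A$ was treated by S.~Ko\v{z}i\'{c} and
A.~Molev~\cite{km}. For the rational $R$-matrices of the other classical types, M.~Butorac, N.~Jing
and S.~Ko\v{z}i\'{c}~\cite{bjk} found the whole center in type $B$ and proper subalgebras of it
in types $C$ and $D$. Trigonometric quantum vertex algebras of these types were constructed
in~\cite{k}, and further central elements in the trigonometric type $A$ appear in~\cite{bjk2}.
We know of no complete description of the center beyond these three solved cases.

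This paper gives such a description in general. Let $\g$ be any simple Lie algebra, let $r(u)$
be any unitary classical $r$-matrix whose polar part is $\Omega/u$, and take any quantization of
$r(u)$ in the sense of~\cite{ek3}. We show that there is exactly one level $c_\cri\in\CC[[h]]$ at
which the center is nontrivial, and that $c_\cri\equiv-h^\vee$ modulo $h$. At this level the center
is the $h$-adically completed polynomial algebra in the derivatives of ${\rm rank}\,\g$ elements
$\Theta_j$, and its classical limit is all of $\z(\widehat\g)$
(Theorems~\ref{thm:gen}--\ref{thm:noncrit}). In particular, this settles the elliptic case and
the rational types $C$ and $D$, and it covers the exceptional types. The center
depends only on the vertex operators. For the algebras not already constructed in \cite{ek5,bjk} we
define these operators by the Etingof--Kazhdan formula; the remaining axioms of a quantum vertex
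algebra are neither used nor re-derived here.

The earlier proofs rest on fusion procedures and on explicit formulas for generators of
$\z(\widehat\g)$. Neither is available uniformly in $\g$, and we replace them by two arguments.
First, the fundamental Weyl modules of $\g[t]$ have no second self-extensions, as a consequence of
the BGG reciprocity of V.~Chari and B.~Ion~\cite{ci}. They therefore survive in every quantization.
Their twisted traces are central elements of the kind introduced by N.~Reshetikhin and
M.~Semenov-Tian-Shansky~\cite{rs}; see also~\cite{fr}. Second, an induction inside Drinfeld's
subalgebra $\Uc'$ finds polynomials in these traces which are divisible by the largest possible
powers of $h$. This yields the $\Theta_j$ by a finite procedure, though not by closed formulas.
The idea of extracting classical central elements from transfer matrices goes back to
D.~Talalaev~\cite{t}. The results closest to our second step are those of A.~Ilin and
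L.~Rybnikov~\cite{ir} on limits of Bethe subalgebras in Yangians, and those of B.~Enriquez and
G.~Halbout~\cite{eh} on traces for coboundary Lie bialgebras. The final passage from generators
to the whole center is as in~\cite{jkmy}.

\section{Quantized universal enveloping algebra}
\label{sec:que}

Let $\g$ be a simple complex Lie algebra of rank $n$ with a nonzero invariant form $(\,,)$.
For dual bases $e_a,e^a$ put $\Omega=\sum e_a\ot e^a$, and let $2h^\vee$ be the eigenvalue of
$\sum e_ae^a$ in the adjoint representation. Tensor products of $\CC[[h]]$-modules are
$h$-adically completed, a bar denotes reduction modulo $h$, and $\KK=\CC((u))[[h]]$.

By an {\em $r$-matrix} we mean a solution $r(u)\in\Omega/u+\g\ot\g[[u]]$ of the classical
Yang--Baxter equation with $r_{21}(-u)=-r_{12}(u)$. Expand $r(t-u)$ in nonnegative powers of $u$
and let $\ag\subset\g((t))$ be the span of the first tensor components of the coefficients.
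It is well known (see \cite[Chapter~2]{ek3}) that $\ag$ is a Lie subalgebra complementary to
$\g[[t]]$, stable under $\di=-d/dt$ and isotropic for the form
$\langle x,y\rangle=\Res\,(x,y)\,dt$. This form identifies $\g[[t]]$ with $\ag^*$, and
$\ag$ is a Lie bialgebra with the cobracket given by
$\langle\delta(x),X\ot Y\rangle=\langle x,[X,Y]\rangle$. We regard $\Sym(\ag)$ as the algebra of
polynomial functions on $\g[[t]]$. It is the graded algebra of $\U(\ag)$ with respect to the
Poincar\'e--Birkhoff--Witt filtration $\U(\ag)_{\leqslant k}$.

Let $\Uc$ be a topologically free Hopf algebra over $\CC[[h]]$ with $\Uc/h\Uc=\U(\ag)$, such that
$h^{-1}(\Delta-\Delta^{\rm op})$ reduces to $\delta$ on $\ag$. Suppose that $\di$ lifts to a
derivation $\di$ of both the algebra and the coalgebra $\Uc$. Put $\Delta_0=\ve$ and
$\Delta_k=({\rm id}-\ve)^{\ot k}\Delta^{(k)}$ for $k\geqslant1$, where
$\Delta^{(k)}:\Uc\to\Uc^{\ot k}$ is the iterated coproduct. Following \cite[Section~7]{d1}, consider
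the closed $\di$-stable subalgebra
\[
\Uc'=\{x\in\Uc\mid\Delta_k(x)\in h^k\,\Uc^{\ot k}\text{ for all }k\}.
\]
For $x\in\Uc'$ the reduction of $h^{-k}\Delta_k(x)$ is primitive in each tensor factor, because
$\Delta_{k+1}(x)$ is divisible by $h^{k+1}$. So it lies in $\ag^{\ot k}$. Let $J_k(x)$ be its image in
$\Sym^k(\ag)$ divided by $k!$, and let $J(x)=\sum_kJ_k(x)$. Note that $J(h\,\Uc')=0$.

Let $W$ be a finite-dimensional vector space. A matrix $M=1+hm\in\End W\ot\Uc$ is called
{\em multiplicative} if $\Delta(M_{ij})=\sum_kM_{ik}\ot M_{kj}$. We abbreviate this to
$\Delta(M)=M^{(1)}M^{(2)}$. In this case $S(M)=M^{-1}$, $\bar m\in\End W\ot\ag$ and
$\delta(\bar m)=[\bar m^{(1)},\bar m^{(2)}]$. Hence
\[
\rho_M(X)=\langle\bar m,X\rangle
\]
is a continuous representation of $\g[[t]]$ on $W$. We write $M(u)=e^{u\di}M$, and use subscripts
for copies of matrices in tensor products. If $M$ and $N$ are multiplicative, then so are
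$M_1N_2$, $M^\vee=(M^{-1})^t$, $\left(\begin{smallmatrix}M&\di M\\0&M\end{smallmatrix}\right)$, and
$M(b)$ for $b\in h\CC[[h]]$.

\begin{lem}\label{lem:J}
{\rm(i)} If $y\in\Uc$ and $h^ky\in\Uc'$, then $\bar y\in\U(\ag)_{\leqslant k}$, and the symbol of
$\bar y$ in degree $k$ is $J_k(h^ky)$.

{\rm(ii)} The entries of a multiplicative matrix $M$ lie in $\Uc'$. For
$D\in1+h\End W[[h]]$ we have $J(\tr MD)(X)=\tr e^{\rho_M(X)}$.
\end{lem}

\begin{proof}
In $\U(\ag)$ the kernel of $\Delta_{k+1}$ is $\U(\ag)_{\leqslant k}$, and on this subspace
$\Delta_k$ is the polarization of the symbol. This gives (i). Part (ii) follows from
$\Delta_k(M)=h^km^{(1)}\dots m^{(k)}$.
\end{proof}

The next definition is the matrix form of the notion of a $\di$-copseudotriangular
structure \cite[Section~1.4]{ek3}.

\begin{defin}\label{def:quant}
A {\em quantization of $r(u)$} is a pair $(\Uc,\di)$ as above together with a $\CC[[h]]$-bilinear
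form $B:\Uc'\times\Uc'\to\KK$ having the following properties. Here $M,N$ are arbitrary
multiplicative matrices, $B$ is applied entrywise, and $R_{MN}(u)=B(M,N)$.
\begin{enumerate}
\item[(a)] The map $B(\,\cdot\,,N)$ is a unital algebra homomorphism, and $B(M,\,\cdot\,)$ extends to a
unital anti-homomorphism defined on $\Uc$.
\item[(b)] $B(\di x,y)=-B(x,\di y)=\frac{d}{du}B(x,y)$.
\item[(c)] $R_{MN}(u)\,M_1(u)\,N_2=N_2\,M_1(u)\,R_{MN}(u)$.
\item[(d)] $R_{MN}(u)\equiv1-h\,(\rho_M\ot\rho_N)\,r(u+t_1-t_2)$ modulo $h^2$, the series being
expanded in nonnegative powers of $t_1$ and $t_2$.
\end{enumerate}
\end{defin}

Every $r$-matrix has a quantization. Indeed, $r(u)$ defines a nondegenerate
$\di$-copseudotriangular structure on $\ag$, and by \cite[Theorem~1.18]{ek3} it is the
classical limit of such a structure $B$ on $\Uc'$ for a suitable $\Uc$.
The extension required in (a) exists because $B(M,\,\cdot\,)$ is divisible by $h$ on the maximal ideal
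$\mathfrak m$ of $\Uc'$, while $\Uc$ is the completion of $\sum_jh^{-j}\mathfrak m^j$.
For $r(u)=\Omega/u$ one can take the dual Yangian of $\g$; see \cite[Chapter~3]{ek3}.
The algebras defined by $R$-matrix presentations fit in as follows; the proof is in
Appendix~\ref{app:R}.

\begin{prop}\label{prop:R}
Let $\g\subset\End W$ and let $R(u)\in\End W\ot\End W\ot\KK$ satisfy $R_{12}(u)R_{21}(-u)=1$ and
$R(u)\equiv1-h\,r(u)$ modulo $h^2$. Let $\Uc$ be a topologically free Hopf algebra which is
topologically generated by the coefficients of $m(u)\in\End W\ot\Uc[[u]]$, where
$L^+(u)=1+h\,m(u)$ satisfies $\Delta(L^+(u))=L^+(u)^{(1)}L^+(u)^{(2)}$ and
\begin{equation}\label{RTT}
R(u-v)\,L^+_1(u)\,L^+_2(v)=L^+_2(v)\,L^+_1(u)\,R(u-v).
\end{equation}
Suppose that $\bar m(u)\in\g\ot(\Uc/h\Uc)[[u]]$, that $\di L^+(u)=\frac d{du}L^+(u)$ defines a
derivation, and that $L^+_1(v)\mapsto R_{01}(u-v)^{-1}$ defines a homomorphism
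$\pi(u):\Uc\to\End W\ot\KK$. Then $\Uc$ is a quantization of $r(u)$, with
$B(L^+(0),L^+(0))=R(u)$.
\end{prop}

\begin{example}\label{ex:R}
The hypotheses hold in the following cases.

(i) The algebra $\U_0(R)$ of \cite{ek5}, where $\g=\mathfrak{sl}_N$ has the trace form and $R$ is the
normalized rational, trigonometric or elliptic $R$-matrix. It is defined by \eqref{RTT} and
$\qdet L^+(u)=1$. See \cite[Section~1]{ek4}, where it is also shown that $S^2L^+(u)=L^+(u+Nh)$.

(ii) The dual Yangian of $\g=\mathfrak o_N$ ($N\geqslant5$) or $\mathfrak{sp}_N$, with half the
trace form and the normalized $R$-matrix of \cite[Section~1]{bjk}. It is defined by \eqref{RTT} and
$L^+(u)L^+(u+\kappa h)'=1$, where the prime is the transposition defining $\g$ and
$\kappa=h^\vee/2=N/2\mp1$. The last relation gives $S^2L^+(u)=L^+(u+2\kappa h)$.
\end{example}

From now on we fix a quantization. Our first task is to find enough multiplicative matrices.
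Denote by $V(\lambda)$ the irreducible $\g$-module of highest weight $\lambda$, and by
$\omega_1,\dots,\omega_n$ the fundamental weights. The next lemma is proved in Appendix~\ref{app:W}.

\begin{lem}\label{lem:W}
For each $i$ there is a finite-dimensional graded $\g[t]$-module $(W_i,\rho_i)$ with the following
properties. As a $\g$-module it is the sum of $V(\omega_i)$ and modules $V(\lambda)$ with
$\lambda<\omega_i$. The continuous cohomology $H^2(\g[[t]],\End W_i)$ is zero, and
$H^1(\g[[t]],\End W_i)$ is spanned by the cocycle $X\mapsto\rho_i(dX/dt)$.
\end{lem}

\begin{prop}\label{prop:M}
For each $i$ there is a multiplicative matrix $M^i$ with $\rho_{M^i}=\rho_i$. Any other such matrix
has the form $D\,M^i(b)\,D^{-1}$ with $D\in1+h\End W_i[[h]]$ and $b\in h\CC[[h]]$.
\end{prop}

\begin{proof}
We use obstruction theory in the style of \cite{d2}. Put $E=\End W_i$ and
$C^p=E\ot(\ker\ve)^{\ot p}$. Matrix multiplication and concatenation make $C=\bigoplus C^p$ a
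differential graded algebra, with the differential equal to $d=-\Delta_2$ on $\ker\ve$ and zero on $E$.
For $m\in C^1$ put
\[
\Phi(m)=dm+h\,m^2,\qquad d_m=d+h\,[m,\,\cdot\,].
\]
Then $1+hm$ is multiplicative if and only if $\Phi(m)=0$. We have
\begin{equation}\label{bianchi}
d_m\Phi(m)=0,\qquad\Phi(m+\xi)=\Phi(m)+d_m\xi+h\,\xi^2.
\end{equation}
Let $\Alt$ be the antisymmetrizing projector on the factors $\ker\ve$. The complex $C/hC$ is the cobar
complex of $\U(\ag)$ tensored with $E$. Hence $\Alt$ kills its coboundaries, and each of its
cocycles $\varphi$ is cohomologous to $\Alt\varphi$, which lies in $E\ot\Lambda^p\ag$; see
\cite[Section~2]{d2}. This is the space of continuous $p$-cochains of $\g[[t]]$ with values in $E$.

Choose $m$ such that $\langle\bar m,\,\cdot\,\rangle=\rho_i$.
If $\xi\in C^p$ and $\bar\xi\in E\ot\Lambda^p\ag$, then $d_m\xi\in hC$ and
\begin{equation}\label{CE}
\Alt(h^{-1}d_m\xi)\equiv d_{\rm CE}\,\bar\xi\mod h,
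\end{equation}
where $d_{\rm CE}$ is the Chevalley--Eilenberg differential. Indeed, $\Alt\circ\,d$ does not change
when $\Delta_2$ is replaced with $\frac12(\Delta-\Delta^{\rm op})$. So the left hand side of \eqref{CE}
is the derivation equal to $-\frac12\delta$ on $\ag$ and to $[\bar m,\,\cdot\,]$ on $E$.

Suppose that $\Phi(m)=h^s\varphi$; initially this holds with $s=1$. By \eqref{bianchi},
$\bar\varphi$ is a cocycle, and adding $h^s\eta$ to $m$ adds $d\bar\eta$ to $\bar\varphi$. So we may assume that
$\bar\varphi\in E\ot\Lambda^2\ag$. If $s=1$, then
$2\bar\varphi=[\bar m^{(1)},\bar m^{(2)}]-\delta(\bar m)=0$, as $\rho_i$ is a representation.
If $s\geqslant2$, then $d_{\rm CE}\,\bar\varphi=0$ by \eqref{bianchi} and \eqref{CE}.
By Lemma~\ref{lem:W} there is $\xi\in C^1$ with $\bar\xi\in E\ot\ag$ and
$\bar\varphi=-d_{\rm CE}\,\bar\xi$. Replace $m$ with $m+h^{s-1}\xi$. Since $2s-1>s$, we now have
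$\Phi(m)=h^s\varphi'$ with $\Alt\bar\varphi'=0$. So $\bar\varphi'$ is a coboundary, and a further
correction of order $h^s$ gives $\Phi(m)\in h^{s+1}C$. These corrections converge and preserve
$\bar m$, which proves the existence.

Now let $m$ and $m'=m+h^s\xi$ be two solutions, $s\geqslant1$. Then $d_m\xi=-h^{s+1}\xi^2$, so
$\bar\xi\in E\ot\ag$ and $d_{\rm CE}\,\bar\xi=0$. By Lemma~\ref{lem:W},
$\bar\xi=\beta\,\di\bar m+[A,\bar m]$ for some $\beta\in\CC$ and $A\in E$. After replacing $M=1+hm$ with
$(1+h^sA)M(\beta h^s)(1+h^sA)^{-1}$ we get $m'\equiv m$ modulo $h^{s+1}$. Iterating gives the second claim.
\end{proof}

The common kernel of all $\rho_M$ is a closed ideal of $\g[[t]]$ stable under $d/dt$. It is proper by
Proposition~\ref{prop:M}, and hence zero. Thus the entries of the matrices $\bar m$, taken over
all multiplicative $M=1+hm$, span $\ag$.

\begin{prop}\label{prop:cross}
There exist $c_\cri\in\CC[[h]]$ and $D^i\in1+h\End W_i[[h]]$ such that
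\begin{equation}\label{cross}
S^2(M^i)=D^i\,M^i(-h\,c_\cri)\,(D^i)^{-1},\qquad i=1,\dots,n.
\end{equation}
Moreover, $R_{M^iM^j}(u)$ commutes with $D^i\ot D^j$.
\end{prop}

\begin{proof}
Since $S^2\equiv{\rm id}$ modulo $h$, Proposition~\ref{prop:M} gives
$S^2(M^i)=D^iM^i(b_i)(D^i)^{-1}$ for some $b_i\in h\CC[[h]]$. Property (a) implies
\[
R_{M^\vee N}=(R_{MN}^{-1})^{t_1},\qquad R_{MN^\vee}=(R_{MN}^{t_2})^{-1},
\]
and so $R_{M^\vee N^\vee}=R_{MN}^{t_1t_2}$. As $M^{\vee\vee}=S^2(M)$, the matrix $R_{MN}$ does not change
when $S^2$ is applied to both $M$ and $N$. For $R(u)=R_{M^iM^j}(u)$, property (b) now gives
\[
R(u)=(D^i\ot D^j)\,R(u+b_i-b_j)\,(D^i\ot D^j)^{-1}.
\]
Hence $f(u)=h^{-2}\tr\,(R(u)-1)^2$ is invariant under the shift by $b_i-b_j$. Positive powers of
$t_1,t_2$ raise the grading, so by (d) we have
$\bar f(u)=\tr r(u)^2=u^{-2}\tr\Omega^2+\cdots$, with the traces taken over $W_i\ot W_j$.
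Here $\tr\Omega^2\ne0$, since both $\g$-modules are nontrivial. But
$f(u+b)-f(u)=b\,(\bar f\,'(u)+O(h))$ for $b\in h\CC[[h]]$. Therefore $b_i=b_j$, and both claims follow.
\end{proof}

\section{Quantum affine vertex algebra}

\subsection{Vertex operators and their classical limit}

Fix a {\em level} $c\in\CC[[h]]$ and put $\tau^\pm=e^{\pm hc\di/2}$. In Sweedler's notation, define
\[
\gamma_c:\Uc\to\Uc\ot\Uc,\qquad
\gamma_c(v)=\sum\tau^-(v_{(1)})\,\tau^+(Sv_{(3)})\ot v_{(2)}.
\]
It satisfies
\begin{equation}\label{prod}
\gamma_c(xy)=\sum\big(\tau^-(x_{(1)})\ot x_{(2)}\big)\,\gamma_c(y)\,\big(\tau^+(Sx_{(3)})\ot1\big).
\end{equation}
For a multiplicative matrix $M$, the map $\pi_M(u)=B(M,S^{-1}(\,\cdot\,))$ is a homomorphism on $\Uc$
which sends $N$ to $R_{MN}(u)^{-1}$. The {\em annihilation operator}
$M^-(u)=(\pi_M(u)\ot{\rm id})\,\gamma_c$ therefore acts on multiplicative matrices by
\[
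M^-_0(u)\,N_1=R_{MN}(u+hc/2)^{-1}\,N_1\,R_{MN}(u-hc/2),
\]
as in \cite[Lemma~2.1]{ek5} and \cite[Section~3.2]{km}. Its $\KK$-linear extension is congruent to $1$
modulo $h$, and so is invertible. The {\em vertex operators} are
\begin{equation}\label{Y}
Y(M,z)=M(z)\,M^-(z+hc/2)^{-1},
\end{equation}
where $M(z)$ acts by left multiplication. We write $\Uc_c$ for $\Uc$ equipped with these operators.
Call a series {\em regular} if it has no negative powers of the variable. The {\em center}
$\z(\Uc_c)$ is the set of $v\in\Uc$ such that $Y(M,z)v$ is regular for all $M$.

We will squeeze the center between two submodules. The first is
\[
I_c=\{v\in\Uc\mid\gamma_c(v)=1\ot v\}.
\]
It is $\di$-stable, and it is a subalgebra by \eqref{prod}. To define the second, fix one multiplicative matrix
$M$ with $\rho_M\ne0$, write $M^-(u)^{-1}=1+h\,\mu_c(u)$, and put
\[
Z_c=\{v\in\Uc\mid\mu_c(u)v\text{ is regular}\}=\{v\in\Uc\mid Y(M,z)v\text{ is regular}\}.
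\]
Both submodules are closed and {\em saturated}: they contain $v$ whenever they contain $hv$.
For $v\in I_c$ and any $N$ we have $Y(N,z)v=N(z)v$. Hence
\begin{equation}\label{squeeze}
I_c\subset\z(\Uc_c)\subset Z_c.
\end{equation}
We will prove that $I_c=Z_c$ for all $c$.

In the cases of Example~\ref{ex:R}, $\Uc_c$ is the quantum vertex algebra of \cite{ek5} or
\cite{bjk}; for $\mathfrak{sp}_N$ our $c$ is twice the level of \cite{bjk}. Its center in the sense of
\cite{jkmy} consists of those $v$ for which $Y(w,z)v$ is regular for all $w\in\Uc$. This set
also lies between $I_c$ and $Z_c$, if we take $M=L^+(0)$. So the two definitions agree.
The product $w_{-1}v$ of \cite{jkmy} is then the product in $\Uc$, because
$Y(w,z)v=(e^{z\di}w)v$ for $v\in I_c$.

Let $V^k(\g)$ be the vacuum module of level $k$ over the central extension of $\g((t))$ with the
cocycle $\langle dX/dt,Y\rangle$. The cocycle vanishes on $\ag$, so we may identify $V^k(\g)$ with
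$\U(\ag)$. The {\em Feigin--Frenkel center} is $\z(\widehat\g)=V^{-h^\vee}(\g)^{\g[[t]]}$.

\begin{lem}\label{lem:cl}
Let $k=\bar c$. Modulo $h$, the operator $\mu_c(u)$ equals
\begin{equation}\label{mu}
(\rho_M\ot{\rm id})\,r(u+t_1-t_2),
\end{equation}
where the second tensor factor acts on $V^k(\g)$.
\end{lem}

\begin{proof}
As $\U(\ag)$ is cocommutative, $\gamma_c(v)\equiv1\ot v+h\,\Gamma(\bar v)$ modulo $h^2$ for a linear map
$\Gamma:\U(\ag)\to\U(\ag)^{\ot2}$, and $\Gamma(1)=0$. Expanding
$\gamma_c(N)=(\tau^-N)^{(1)}N^{(2)}(\tau^+N^{-1})^{(1)}$ for multiplicative $N$, we find
\[
\Gamma(x)=\delta(x)-k\,\di x\ot1,\qquad x\in\ag.
\]
By \eqref{prod}, for $x\in\ag$ and $y\in\U(\ag)$,
\[
\Gamma(xy)=\Gamma(x)(1\ot y)+[x\ot1,\Gamma(y)]+(1\ot x)\Gamma(y).
\]
Thus $\Gamma$ takes values in $\ag\ot\U(\ag)$. For $X\in\g[[t]]$ put
$X\circ y=-(\langle\,\cdot\,,X\rangle\ot{\rm id})\Gamma(y)$. Decompose $[X,x]=[X,x]_\ag+[X,x]_+$
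according to $\g((t))=\ag\oplus\g[[t]]$. The invariance of $\langle\,,\rangle$ and the isotropy of
$\ag$ and $\g[[t]]$ turn the two formulas above into
\[
X\circ(xy)=[X,x]_\ag\,y+k\,\langle dX/dt,x\rangle\,y+[X,x]_+\circ y+x\,(X\circ y).
\]
Together with $X\circ1=0$, this is the recursion that defines the action of $\g[[t]]$ on $V^k(\g)$.
So $\circ$ is that action. Finally, (d) shows that the reduction of $\pi_M(u)$ sends $x\in\ag$ to
$(\rho_M\ot\langle x,\,\cdot\,\rangle)\,r(u+t_1-t_2)$. The lemma follows from
$\bar\mu_c(u)=-(\bar\pi_M(u)\ot{\rm id})\Gamma$.
\end{proof}

Let $L_0$ be the grading operator of $V^k(\g)$. Its kernel is spanned by the vacuum vector.

\begin{lem}\label{lem:inv}
Let $A$ be a commutative $\CC$-algebra, let $k\in A$, and let $v$ belong to the module $V^k(\g)$
defined over $A$. If \eqref{mu} sends $v$ to a regular series, then $\g[[t]]\,v=0$ and
$(k+h^\vee)L_0v=0$.
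\end{lem}

\begin{proof}
Suppose that $\g[[t]]\,v\ne0$. Let $q$ be the largest integer with $\g t^qv\ne0$, and let $p$ be the
largest integer with $\rho_M(\g t^p)\ne0$. The coefficient of $u^{-p-q-1}$ in our series is
\[
(-1)^p\binom{p+q}{p}\sum_a\rho_M(e_at^p)\ot(e^at^q)\,v.
\]
It is nonzero, since $\rho_M$ is injective on the simple $\g$-module $\g t^p$. This contradiction proves the first
claim. For the second, recall that the Segal--Sugawara operator
$\frac12\sum_ae_ae^a+\sum_{a}\sum_{j>0}(e_at^{-j})(e^at^j)$ acts on $V^k(\g)$ as $(k+h^\vee)L_0$.
\end{proof}

In particular, the classical limit of any element of $Z_c$ is $\g[[t]]$-invariant. Its symbol is then
an invariant of the coadjoint action in $\Sym(\ag)$. Let $P_1,\dots,P_n$ be homogeneous free generators of
$\CC[\g]^\g$, of degrees $d_1,\dots,d_n$, and regard them as the functions $X\mapsto P_j(X(0))$ on
$\g[[t]]$. We will use the following known fact (\cite{rt}; see \cite[Theorem~3.4.2]{f}):
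\begin{equation}\label{RT}
\Sym(\ag)^{\g[[t]]}\text{ is freely generated by the }\di^sP_j,\qquad1\leqslant j\leqslant n,\ s\geqslant0.
\end{equation}

\subsection{The center of the quantum affine vertex algebra}

We call the element $c_\cri$ of Proposition~\ref{prop:cross} the {\em critical level}, and write
$I_\cri$, $Z_\cri$, $\Uc_\cri$ for the corresponding objects. Introduce the transfer matrices
\[
\phi_i=\tr M^iD^i,\qquad i=1,\dots,n,
\]
and let $\Tc\subset\Uc'$ be the $\CC[[h]]$-subalgebra generated by all $\di^s\phi_i$.

\begin{prop}\label{prop:tr}
If $N$ is multiplicative, $D\in1+h\End W[[h]]$ and $S^2(N)=D\,N(-hc)\,D^{-1}$, then
$\tr ND\in I_c$. The algebra $\Tc$ is commutative and is contained in $I_\cri$.
\end{prop}

\begin{proof}
The hypothesis gives $D\,\tau^-(N)=\tau^+(S^2N)\,D$. Therefore
\begin{align*}
\gamma_c(\tr ND)&=\sum_{i,j,k,l}D_{ji}\,\tau^-(N_{ik})\,\tau^+(SN_{lj})\ot N_{kl}\\
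&=\sum_{j,k,l,p}\tau^+\big(S^2(N_{jp})\,S(N_{lj})\big)D_{pk}\ot N_{kl}.
\end{align*}
Since $\sum_jS^2(N_{jp})S(N_{lj})=S\big(\sum_jN_{lj}S(N_{jp})\big)=\delta_{lp}$, this equals
$1\ot\tr ND$. By \eqref{cross} we get $\Tc\subset I_\cri$.

Next, write (c) as $M^i_1(u)M^j_2=R(u)^{-1}M^j_2M^i_1(u)R(u)$ with $R=R_{M^iM^j}$. Multiply on the right by
$D^i\ot D^j$, which commutes with $R(u)$, and take the trace. This shows that $e^{u\di}\phi_i$
commutes with $\phi_j$. Applying powers of $\di$, we conclude that $\Tc$ is commutative.
\end{proof}

\begin{thm}\label{thm:gen}
For each $j=1,\dots,n$ there is $\Theta_j\in I_\cri$ such that $h^{d_j}\Theta_j\in\Tc$, and
$\overline\Theta_j$ lies in $\U(\ag)_{\leqslant d_j}$ and has the symbol $P_j$.
\end{thm}

\begin{proof}
We use induction on $d=d_j$. Suppose that $\Theta_i$ has been constructed whenever $d_i<d$.
We first prove the following claim.
\begin{quote}
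$(*)$ If $v\in I_\cri$ and $\bar v\in\U(\ag)_{\leqslant e}$ with $0\leqslant e<d$, then
$\bar v=\bar y$ for some $y\in I_\cri$ with $h^ey\in\Tc$.
\end{quote}
The symbol of $\bar v$ in degree $e$ is invariant. By \eqref{RT} it is a linear combination of
monomials of total degree $e$ in the $\di^sP_i$, and only those $i$ with $d_i<d$ occur. Let $y_0$ be the same
combination of monomials in the $\di^s\Theta_i$. Then $y_0\in I_\cri$, $h^ey_0\in\Tc$, and
$\bar v-\bar y_0$ has degree less than $e$. So $(*)$ follows by induction on $e$.

A monomial in $\phi_1,\dots,\phi_n$ has the form $\tr ND$, where $N$ is a tensor product of the
matrices $M^i$. By Lemma~\ref{lem:J}(ii), $J$ sends it to the corresponding product of the
characters $\tr_{W_i}e^{X(0)}$; here we use that $t\g[[t]]$ raises the grading of $W_i$.
By Lemma~\ref{lem:W}, the characters of the $W_i$ generate the character ring of $\g$.
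Further, on a Cartan subalgebra every polynomial agrees, up to any given order at zero, with a
linear combination of exponentials of integral weights. Average over the Weyl group and apply the
Chevalley restriction theorem. This gives an element $x\in\CC[\phi_1,\dots,\phi_n]$ such that
\begin{equation}\label{Jx}
J_e(x)=0\quad\text{for }e<d,\qquad J_d(x)=P_j.
\end{equation}

Adding an element of $h\Tc$ to $x$ does not affect \eqref{Jx}. We will use such changes to make
$x$ divisible by $h^d$ in $\Uc$. Suppose that $x=h^ev$ with $0\leqslant e<d$. Then $v\in I_\cri$ by
saturation. By Lemma~\ref{lem:J}(i), $\bar v\in\U(\ag)_{\leqslant e}$, and its symbol in degree $e$ is
$J_e(x)=0$. If $e=0$, this says that $x\in h\Uc$. If $e>0$, then $\bar v\in\U(\ag)_{\leqslant e-1}$,
and $(*)$ provides $y$ with $\bar y=\bar v$ and $h^{e-1}y\in\Tc$. Then $h^ey\in h\Tc$ and
$x-h^ey\in h^{e+1}\Uc$, and we replace $x$ with this difference.
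After $d$ steps we have $x\in\Tc\cap h^d\Uc$. The element $\Theta_j=h^{-d}x$ has the required
properties by Lemma~\ref{lem:J}(i) and \eqref{Jx}.
\end{proof}

\begin{thm}\label{thm:center}
The critical level satisfies $c_\cri\equiv-h^\vee$ modulo $h$. The center $\z(\Uc_\cri)$ coincides with
$I_\cri$ and $Z_\cri$ and is a commutative algebra. The elements $\di^s\Theta_j$ are algebraically
independent, and
\[
\z(\Uc_\cri)=\CC\big[\,\di^s\Theta_j\mid1\leqslant j\leqslant n,\ s\geqslant0\,\big][[h]].
\]
Its reduction modulo $h$ is the whole Feigin--Frenkel center. Thus
$\z(\Uc_\cri)\cong\z(\widehat\g)[[h]]$ as algebras with derivation.
\end{thm}

\begin{proof}
The vector $\overline\Theta_1$ is not a multiple of the vacuum, so $\bar c_\cri=-h^\vee$ by
Lemmas~\ref{lem:cl} and~\ref{lem:inv}. The elements $\di^s\Theta_j$ commute, since $\Tc$ is commutative
and $\Uc$ has no torsion. Their classical limits lie in $\z(\widehat\g)$ and have the symbols
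$\di^sP_j$. By \eqref{RT} and induction on the degree, these limits freely generate $\z(\widehat\g)$.
Hence the $\di^s\Theta_j$ generate a completed polynomial algebra $\mathcal A\subset I_\cri$ whose reduction
is $\z(\widehat\g)$.

If $v\in Z_\cri$, then $\bar v\in\z(\widehat\g)$, so $v=a+hv'$ with $a\in\mathcal A$. By saturation,
$v'\in Z_\cri$. Iterating, we get $v\in\mathcal A$. Now \eqref{squeeze} shows that
$\mathcal A=I_\cri=\z(\Uc_\cri)=Z_\cri$.
\end{proof}

Note that the Feigin--Frenkel theorem was not used. Since quantizations exist for every $\g$,
the argument also reproves that $\z(\widehat\g)$ is a polynomial algebra on the derivatives of $n$
vectors with the symbols $P_j$.

It remains to consider the other levels, including those congruent to $c_\cri$ modulo $h$.

\begin{thm}\label{thm:noncrit}
If $c\in\CC[[h]]$ and $c\ne c_\cri$, then $\z(\Uc_c)=I_c=Z_c=\CC[[h]]\cdot1$.
\end{thm}

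\begin{proof}
By saturation it suffices to show that $\bar v$ is a scalar for each $v\in Z_c$. If
$\bar c\ne-h^\vee$, this follows from Lemmas~\ref{lem:cl} and~\ref{lem:inv}.
Otherwise, $c\equiv c_\cri+\beta h^s$ modulo $h^{s+1}$ with $s\geqslant1$ and $\beta\in\CC^\times$.
Modulo any power of $h$, the operator $\mu_c$ depends polynomially on $c$. Hence
\[
\mu_c\equiv\mu_\cri+\beta h^s\nu\mod h^{s+1},
\]
where $\nu$ is the derivative of the operator \eqref{mu} with respect to $k$ at $k=-h^\vee$.

Suppose that $v=a+h^jw$ with $a\in I_\cri$ and $j<s$; we can start with $a=0$ and $j=0$. As $\mu_\cri a=0$,
we have $\mu_cv\equiv h^j\mu_\cri w$ modulo $h^s$. So $\bar\mu_\cri\bar w$ is regular and
$\bar w\in\z(\widehat\g)$. By Theorem~\ref{thm:center} we can change $a$ so as to increase $j$.
Thus we may write $v=a+h^sw$ with $a\in I_\cri$.

Now $\bar\mu_\cri\bar v=0$, and the coefficient of $h^s$ in $\mu_cv$ shows that
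$\bar\mu_\cri\bar w+\beta\nu\bar v$ is regular. This means that the vector $\bar v+\epsilon\bar w$
satisfies the hypothesis of Lemma~\ref{lem:inv} over $A=\CC[\epsilon]/(\epsilon^2)$ with
$k=-h^\vee+\beta\epsilon$. Therefore $\beta\epsilon L_0\bar v=0$, and $\bar v$ is a scalar.
\end{proof}

\begin{cor}\label{cor:R}
In the setting of Proposition~\ref{prop:R}, suppose that $S^2L^+(u)=D\,L^+(u+\varkappa h)\,D^{-1}$ for
some $\varkappa\in\CC$ and $D\in1+h\End W[[h]]$. Then $c_\cri=-\varkappa=-h^\vee$ exactly.
In particular, Theorems~\ref{thm:gen}--\ref{thm:noncrit} hold with $c_\cri=-h^\vee$ for the
rational, trigonometric and elliptic quantum vertex algebras of \cite{ek5}, and for those of types
$B$, $C$ and $D$ in Example~\ref{ex:R}{\rm(ii)}.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:tr}, $\tr L^+(0)D\in I_{-\varkappa}$. This element is not a scalar, because
$J_2$ does not vanish on it by Lemma~\ref{lem:J}(ii). So $c_\cri=-\varkappa$ by
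Theorem~\ref{thm:noncrit}, and $\varkappa=h^\vee$ by Theorem~\ref{thm:center}.
\end{proof}

\begin{remark}
The completed algebras $\U(R)$ of \cite{jkmy,km} and their elliptic counterpart are attached to
$\mathfrak{gl}_N$, so the relation $\qdet L^+(u)=1$ is not imposed. For a normalized $R$-matrix the
series $\qdet L^+(u)$ is central, group-like and sent to $1$ by $\pi$; see \cite[Section~1]{ek4}.
The same then holds for the series $q(u)\equiv1$ modulo $h$ defined by
$q(u)\,q(u-h)\dots q(u-(N-1)h)=\qdet L^+(u)$. The Poincar\'e--Birkhoff--Witt theorem
\cite[Section~3.4]{ek3} gives $\U(R)=\Uc\ot\mathcal P$. Here $\Uc$ is the algebra for
$\mathfrak{sl}_N$, embedded by $L^+(u)\mapsto q(u)^{-1}L^+(u)$, and $\mathcal P$ is the completed
polynomial algebra in the coefficients of $h^{-1}\log q(u)$. The annihilation operators are
$\mathcal P$-linear, so the center of $\U(R)$ is $\z(\Uc_c)\ot\mathcal P$. This recovers the structure of the
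center found in \cite{jkmy,km} and extends it to the elliptic case.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:W}}
\label{app:W}

We work with graded $\g[t]$-modules which are bounded below and have finite-dimensional graded
components. The symbols $\Hom$ and $\Ext^p$ include the direct sum over all grade shifts.
For a finite-dimensional module $W$, the relative Chevalley--Eilenberg resolution identifies
$\Ext^p(W,W)$ with the continuous relative cohomology $H^p(\g[[t]],\g;\End W)$. For $p\leqslant2$ this
equals $H^p(\g[[t]],\End W)$, by the Hochschild--Serre theorem and the Whitehead lemmas.

The module $P(\lambda)=\U(\g[t])\ot_{\U(\g)}V(\lambda)$ is the projective cover of $V(\lambda)$.
The {\em global Weyl module} $\WW(\lambda)$ is its largest quotient with all weights $\leqslant\lambda$.
We need two known facts.
\begin{enumerate}
\item[(1)] The module $P(\lambda)$ has a separated descending filtration by direct sums of grade shifts of the
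$\WW(\mu)$. Their multiplicities are the graded multiplicities of $V(\lambda)$ in the local Weyl modules
of highest weight $\mu$ \cite{ci}. In particular, the kernel $K(\lambda)$ of $P(\lambda)\to\WW(\lambda)$ is
filtered by shifts of the $\WW(\mu)$ with $\mu>\lambda$.
\item[(2)] The module $\WW=\WW(\omega_i)$ is free of finite rank over $\CC[\xi]$, where $\xi$ is the
endomorphism of degree one which acts on the highest vector $w$ as $\alpha_i^\vee t$. Its highest
weight space is $\CC[\xi]w$. See \cite{fl,n} and \cite{ci}.
\end{enumerate}
Take $W_i=\WW/\xi\WW$, the local Weyl module. It has the required $\g$-module structure.

We claim that $\Ext^p(\WW(\mu),W_i)=0$ if either $p\geqslant0$ and $\mu>\omega_i$, or $p\geqslant1$ and
$\mu=\omega_i$. The argument is standard for highest weight categories; cf.~\cite{kl}.
For $p=0$ the claim holds because $\mu$ is not a weight of $W_i$. For $p\geqslant1$ the group in question is a
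quotient of $\Ext^{p-1}(K(\mu),W_i)$, which vanishes by (1) and induction on $p$. The infinite
length of the filtration does no harm. Indeed, for a fixed shift of $W_i$, a sufficiently deep term of the
filtration lies in degrees above those of $W_i$, and so has no extension groups with it.

Apply $\Hom(\,\cdot\,,W_i)$ to the exact sequence $0\to\WW\xrightarrow{\ \xi\ }\WW\to W_i\to0$.
The space $\Hom(\WW,W_i)$ is one-dimensional and $\xi$ acts on it by zero. Hence
$\Ext^1(W_i,W_i)$ is one-dimensional and $\Ext^2(W_i,W_i)=0$.

It remains to check that the cocycle $X\mapsto\rho_i(dX/dt)$ is not a coboundary. Suppose that
$\rho_i(dX/dt)=[\rho_i(X),A]$ for all $X$. Then $A$ commutes with $\g$, so it preserves the line $\CC w$.
Taking $X=\alpha_i^\vee t$, which kills $w$ in $W_i$, we get $w=\rho_i(\alpha_i^\vee)w=0$, a
contradiction. \qed

\section{Proof of Proposition~\ref{prop:R}}
\label{app:R}

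The Hopf algebra $\Uc/h\Uc$ is generated by the coefficients of $\bar m(u)$, which are primitive.
Relation \eqref{RTT} gives
\[
[\bar m_1(u),\bar m_2(v)]=[r_{12}(u-v),\,\bar m_1(u)+\bar m_2(v)].
\]
So these coefficients span a Lie algebra $\mathfrak b$, and $\Uc/h\Uc=\U(\mathfrak b)$.
The series $r_{21}(t-u)\in\g\ot\ag[[u]]$ satisfies the same relation by the classical Yang--Baxter equation, and
its coefficients form a basis of $\ag$. Sending it to $\bar m(u)$ defines a surjection
$\ag\to\mathfrak b$ which respects the bracket, the cobracket and $\di$. The reduction of $\pi(u)$ sends
$\bar m(v)$ to $r(u-v)$, whose coefficients in $v$ are linearly independent because of the pole.
Hence $\mathfrak b=\ag$.

Let $\Fc\subset\Uc'$ be the $\CC[[h]]$-subalgebra generated by the coefficients of the entries of $L^+(u)$.
If $x=h^ky\in\Uc'$, then $\bar y$ is a polynomial of degree at most $k$ in the coefficients of $\bar m(u)$,
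by Lemma~\ref{lem:J}(i). So $x\in\Fc+(\Uc'\cap h^{k+1}\Uc)$. Thus $\Fc$ is dense in $\Uc'$ for the topology of
$\Uc$. It is also clear that $\Fc[h^{-1}]\cap\Uc$ is dense in $\Uc$.

Following \cite[Section~1.5]{ek4}, put
\[
B\big(L_1^+(u_1)\dots L^+_p(u_p),\,L^+_{p+1}(v_1)\dots L^+_{p+q}(v_q)\big)
=\prod_{i=1,\dots,p}^{\longrightarrow}\ \prod_{j=1,\dots,q}^{\longleftarrow}R_{i,p+j}(u+u_i-v_j).
\]
As a function of the second argument, this is the restriction of a tensor product of the
anti-homomorphisms $\pi(u+u_i)\circ S$, which are defined on $\Uc$. By unitarity, as a function of the first
argument it is the restriction of a tensor product of the homomorphisms $\pi(v_j-u)$.
Therefore $B$ is well defined on $\Fc\times\Fc$, and $B(x,y)\in h^k\KK$ whenever $x$ or $y$ lies in $h^k\Uc$.
So $B$ extends by continuity to $\Uc'\times\Uc'$. By the same estimate, for each $x\in\Uc'$ both
$B(x,\,\cdot\,)$ and $B(\,\cdot\,,x)$ extend to $\CC[[h]]$-linear maps $\Uc\to\KK$.

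For elements of $\Fc$, the definition and \eqref{RTT} give property (b) and the identities
\begin{gather*}
B(xx',y)=\sum B(x,y_{(1)})B(x',y_{(2)}),\qquad B(x,yy')=\sum B(x_{(2)},y)B(x_{(1)},y'),\\
\sum B(x_{(1)},y_{(1)})\,e^{u\di}(x_{(2)})\,y_{(2)}=\sum y_{(1)}\,e^{u\di}(x_{(1)})\,B(x_{(2)},y_{(2)}).
\end{gather*}
In each identity, first let one of the arguments to which $\Delta$ is applied tend to an entry of a
multiplicative matrix. Its coproduct then becomes a finite sum, and we can pass to the limit in the
remaining arguments. This proves (a) and (c), while (b) extends directly by continuity.
Finally, for any multiplicative $M$ the entries of $M-1$ are congruent modulo $\Uc'\cap h^2\Uc$ to linear
combinations of the coefficients of the entries of $L^+(u)-1$. So (d) follows from
$R(u)\equiv1-h\,r(u)$ modulo $h^2$. \qed

\end{document}
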